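# Tight Cell-Probe Lower Bounds for Dynamic Filters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a dynamic filter with false-positive rate $\varepsilon$ use $n\log(1/\varepsilon)+O(n)$ bits and constant time per operation? Bender, Farach-Colton, Kuszmaul, Kuszmaul and Liu (STOC 2022) showed that it can when $\log(1/\varepsilon)=O(\log n/\log^{(k)}n)$ for some constant $k$, and left the remaining rates open. We prove that it cannot at any of the remaining rates.

For $\varepsilon=n^{-\Theta(1)}$, we show that $O(n\log^{(k)}n)$ redundant bits force time $\Omega(k)$, and that $R\le n$ redundant bits force time $\Omega(\log^*n+\log(n/R))$. These bounds are tight whenever the redundancy is at least $n/\mathrm{polylog}\,n$. They hold for arbitrary filters in the cell-probe model. We also reduce the error term in the optimal space bound for filters from $o(n)$ to $O(n\sqrt{\varepsilon+n/U}+1)$, and obtain new lower bounds for exact dictionaries over universes of size $n^{1+o(1)}$.

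## 1. Introduction

A *dynamic filter* maintains a set of at most $n$ keys from $[U]$ under insertions and deletions. A query for a member returns yes. A query for a nonmember returns yes with probability at most $\varepsilon$. Logarithms are binary, and $\log^{(k)}$ is the $k$-fold logarithm.

### 1.1 Previous results

**Space.** Over a large universe, even a static filter needs about $n\log(1/\varepsilon)$ bits [3]. Improving on Kuszmaul and Walzer [7], Kuszmaul, Liang and Zhou [6] proved that a dynamic filter needs $n\log(1/\varepsilon)+n\log e-o(n)$ bits when $\varepsilon=o(1)$ and $U=\omega(n/\varepsilon)$. For recent work on constant $\varepsilon$, see [2, 4]. These space lower bounds do not depend on running time.

**Upper bounds on time.** With $\Theta(\log n)$-bit words, Bender et al. [1] give two filters whose guarantees hold with high probability.

- **(A)** Let $k$ be constant and let $1/\varepsilon$ be a power of two with $\omega(1)\le\log(1/\varepsilon)\le\log n/\log^{(k)}n$. Then $O(1)$ time and $n\log(1/\varepsilon)+n\log e+o(n)$ bits suffice.
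- **(B)** Let $\log(1/\varepsilon)=O(\log n)$ and $k\le\log^*n$. Then $O(k)$ time and $n\log(1/\varepsilon)+O(n\log^{(k)}n)$ bits suffice.

They call it "the central open question in the study of filters" whether a time-efficient filter can waste only $O(1)$ bits per key for all $\varepsilon$. Result (A) achieves this in constant time except when $\log(1/\varepsilon)$ is close to $\log n$. The exception includes every polynomially small error rate.

**Lower bounds on time.** For *exact* dictionaries with $U=n^{1+\Theta(1)}$, Li, Liang, Yu and Zhou [8] proved that redundancy $O(n\log^{(k)}n)$ forces time $\Omega(k)$, and that redundancy $R<n$ forces time $\Omega(\log(n/R))$. They gave a matching dictionary for $R\ge n/\mathrm{polylog}\,n$ [9]. D'Ambrosio [5] extended the second lower bound to all $U\ge n^8$.

These proofs use the fact that the memory determines the stored set, which is false for filters. To our knowledge, no superconstant time lower bound was known for general filters.

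### 1.2 Model

Put
$$\alpha=\varepsilon+\frac nU,\qquad b=\log\frac1\alpha,\qquad L=\frac wb,\qquad \eta=\sqrt\alpha+\frac1n,\qquad \Phi=\log\frac{(n/\alpha)^n}{n!}.$$
Here $w\ge\log U$ is the word size, so $L\ge1$. We assume that $\alpha\le1/2$ and that $n$ is sufficiently large. We have $nb\le\Phi\le n(b+\log e)$ and $\Phi=nb+n\log e-O(\log n)$.

The memory has $B$ bits, divided into cells of at most $w$ bits. A probe reads or writes one cell. Computation and a read-only random tape are free. Given the tape, the initial memory is fixed, and each operation is a deterministic procedure that may depend on its key and on its index in the operation sequence. Queries may write. We extend each procedure arbitrarily so that it terminates on every memory string.

A sequence is *legal* if it inserts only absent keys, deletes only present keys, and respects the capacity. For each fixed legal sequence of $s\le n^3$ operations we require the following.

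- Each query for a nonmember returns yes with probability at most $\varepsilon$.
- Each query for a member returns no with probability at most $\alpha/n$.
- The expected total number of probes is at most $ts$. We call $t\ge1$ the *time*.

Ordinary filters have no false negatives. Allowing a few only strengthens our bounds, and it covers structures that fail with sufficiently small inverse-polynomial probability. An exact dictionary is a filter with $\varepsilon=0$.

### 1.3 New results

**Theorem 1.** If $B\le nb+rn$ with $r\ge1$, then
$$t=\Omega\big(\log^*n-\log^*(r+L)\big).$$

**Theorem 2.** Suppose $B\le\Phi+R$ with $R\ge0$, and $h:=\log\frac{n}{R+n\eta}\ge1$. Then
$$t=\Omega\left(\frac{h}{\min\{L\log(2L),\ \log(2Lh)\}}\right).$$

**Theorem 3.** Regardless of time, $B\ge\Phi-O(n\sqrt\alpha+1)$.

The constants in these theorems are absolute. In the following corollaries, $w=\Theta(\log n)$.

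**Corollary 4 (the constant-time threshold).** Let $\varepsilon=o(1)$ and $n/\varepsilon\le U\le n^{O(1)}$. A constant-time dynamic filter with $n\log(1/\varepsilon)+O(n)$ bits exists if and only if $\log(1/\varepsilon)=O(\log n/\log^{(k)}n)$ for some constant $k$.

**Corollary 5 (the tradeoff).** Let $\varepsilon=n^{-\Theta(1)}$ and $n^2/\varepsilon\le U\le n^{O(1)}$.

1. For $1\le k\le\log^*n$, the optimal time with $n\log(1/\varepsilon)+O(n\log^{(k)}n)$ bits is $\Theta(k)$.
2. For $1\le R\le n$, a filter with $\log\frac{(n/\varepsilon)^n}{n!}+R$ bits needs time $\Omega(\log^*n+\log(n/R))$. This is tight for $R\ge n/\mathrm{polylog}\,n$.

**Corollary 6 (small universes).** Let $2n\le U\le n^{O(1)}$. An exact constant-time dictionary with $\log\binom Un+O(n)$ bits exists only if $\log(U/n)=O(\log n/\log^{(k)}n)$ for some constant $k$.

Corollary 6 matches the range of the small-key dictionary of [1]. With $\varepsilon=0$ and $w=\lceil\log U\rceil$, Theorems 1 and 2 also contain the dictionary bounds of [5, 8] quoted above, up to constant factors.

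### 1.4 Method

The framework of [8] compares the true execution of a segment of operations with alternative executions. We use the key idea of D'Ambrosio [5]: an alternative execution counts as consistent only if it obeys *pointwise caps*, and true executions that violate the caps are discarded by Markov's inequality. He caps the number of probes. We also cap the size of the accepted sets. This is needed because the false-positive guarantee says nothing about an execution chosen after seeing the random tape.

Two further ingredients are new.

First, a nearly space-optimal filter must forget the order of its keys (Section 3). For dictionaries this follows by counting. For filters it needs a sharp form of the space lower bound, which we obtain by packing accepted sets along a first-in, first-out sequence. The observation that a fresh key avoids earlier accepted sets comes from previous space bounds; see [6].

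Second, [5, 8] compare two *insertion* sets, and gain only about $1/L$ probes per operation at each scale. That is too weak to locate the threshold in Corollary 4. We compare $\Theta(L)$ *deletion* sets that share the same exceptional cells, so those cells are paid for once (Section 4). This gives $\Omega(1)$ probes per operation at each scale, for every $L$.

## 2. The hard sequence

If $\alpha$ exceeds a small absolute constant, all three theorems are trivial, because then $L=\Omega(\log n)$, $h=O(1)$ and $\Phi=O(n)$. We therefore assume that $\alpha$ and $\eta$ are sufficiently small.

Let $T_0=\lceil n/\eta\rceil$ and $T=T_0+3n$. Then $T\le2n/\eta\le2n^2$ and $T/U\le2\alpha/\eta\le2\eta$. Choose a uniformly random sequence $x_1,\dots,x_T$ of distinct keys, independently of the tape. We call $j$ the *position* of $x_j$. For $j=1,\dots,T$, perform the following.

> **Step $j$.** If $j>n$, run Query$(x_{j-n})$ and Delete$(x_{j-n})$. Then run Insert$(x_j)$.

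Let $C_j$ be the memory after step $j$. Its *yes-set* $Y_j$ consists of the keys $y$ for which Query$(y)$, issued next, would return yes. All entropies and mutual informations below are conditioned on the tape, and "determined by" allows dependence on the tape.

Intervals denote sets of integers. Define
$$I=[n,n+T_0),\qquad J=[2n,n+T_0).$$
Then $|J|\ge T/2$, so the expected total number of probes is at most $3Tt\le6t|J|$.

We use two facts.

- **(F1)** $\mathbb E|Y_j|\le n+\varepsilon U=\alpha U$.
- **(F2)** Given the tape and the keys at any set of other positions, $x_j$ takes each value with probability at most $1/(U-T)\le(1+4\eta)/U\le2/U$.

## 3. A nearly optimal filter forgets order

### 3.1 Packing yes-sets

For $0\le u<v\le u+n\le T$, define
$$G(u,v)=(Y_v\cap Y_{v+1}\cap\dots\cap Y_{u+n})\setminus Y_u .$$
If $u<j\le v$, then $x_j$ is present at all the times $v,\dots,u+n$, of which there are at most $n$. Also $\Pr[x_j\in Y_u]\le2\alpha$, by (F1) and (F2). Hence
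$$\Pr[x_j\notin G(u,v)]\le3\alpha. \tag{1}$$

For $1\le\ell\le n$, let $g(\ell)$ be the average of $\mathbb E|G(v-\ell,v)|/U$ over $v\in I$.

**Lemma 7.** Let $1\le M\le n$ and write $\ell^*=\max\{\ell,M\}$. Then
$$\sum_{\ell=1}^n\log\frac1{g(\ell^*)}\ge\Phi-O(M+n\eta).$$

*Proof.* Let $\ell_1,\dots,\ell_q$ be positive integers with sum $n$, and let $0=s_0<\dots<s_q=n$ be their partial sums. Fix $a\in[0,n+T_0)$ and consider the sets $G_i=G(a+s_{i-1},a+s_i)$.

Each $G_i$ lies in $Y_{a+n}$. If $i<i'$, then $G_i\subseteq Y_{a+s_{i'-1}}$, whereas $G_{i'}$ is disjoint from that set. So the $G_i$ are disjoint, and $\sum_i\mathbb E|G_i|\le\alpha U$.

Sum over $a$. For each $i$, every $v\in I$ occurs as $a+s_i$. Since $n+T_0\le(1+\eta)T_0$, we get
$$g(\ell_1)+\dots+g(\ell_q)\le(1+\eta)\alpha. \tag{2}$$

We now use a standard averaging device. A uniformly random permutation of $[n]$ has $1/\ell$ cycles of length $\ell$ in expectation. Applying (2) to its cycle lengths gives
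$$\sum_{\ell=1}^n\frac{g(\ell)}\ell\le(1+\eta)\alpha.$$
Applying (2) with $\lfloor n/M\rfloor$ parts equal to $M$ gives $g(M)\le(2M/n)(1+\eta)\alpha$. Therefore
$$\sum_{\ell=1}^n \frac{g(\ell^*)}{\ell^*}\le(1+\eta)(1+2M/n)\alpha .$$
Finally, $\prod_\ell\ell^*=n!\,M^M/M!\le n!\,e^M$. The AM–GM inequality yields
$$\prod_{\ell=1}^n g(\ell^*)\le(\alpha/n)^n\,n!\,e^{n\eta+3M}.\qquad\blacksquare$$

### 3.2 A score for memory strings

Fix $1\le M\le n$ and $v\in I$. For a memory string $c$, define $G^c(u,v)$ like $G(u,v)$, with one change. We keep the true $Y_u$, but compute $Y_v,\dots,Y_{u+n}$ by pretending that $C_v=c$ and running steps $v+1,\dots,u+n$.

Those steps query and delete keys at positions at most $u$, and insert keys at positions greater than $v$. Thus **$G^c(u,v)$ is determined by $c$ and the keys at positions outside $(u,v]$.**

For $j\in(v-n,v]$, put $u_j=\min\{j-1,v-M\}$ and
$$f_j^c(y)=\eta+\frac{U\cdot\mathbf 1[y\in G^c(u_j,v)]}{|G^c(u_j,v)|},\qquad F_v(c)=\prod_{j=v-n+1}^v f_j^c(x_j).$$
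The fraction is $0$ if the set is empty. Define
$$\Lambda=\big((1+\eta)(1+4\eta)\big)^n,\qquad \beta_v=B+\log\Lambda-\mathbb E\log F_v(C_v).$$

**Lemma 8.**

1. $0\le B-H(C_v\mid x_1,\dots,x_{v-n})\le\beta_v$.
2. If a random variable $\Pi$ determines the function $F_v(\cdot)$, then $H(C_v\mid\Pi)\le\beta_v$.
3. The average of $\beta_v$ over $v\in I$ is at most $B-\Phi+O(M+n\eta)$.

*Proof.* Let $X^{\rm out}$ list the keys at positions outside $(v-n,v]$. Fix $c$ and $X^{\rm out}$, and expose the remaining keys in order of position. The function $f_j^c$ is known before $x_j$ is exposed, and its mean over $[U]$ is at most $1+\eta$. By (F2),
$$\mathbb E[F_v(c)\mid X^{\rm out},\text{tape}]\le\Lambda. \tag{3}$$

*Part 1.* Let $\mu(c)=\Pr[C_v=c\mid X^{\rm out},\text{tape}]$. By (3),
$$\mathbb E[\mu(C_v)F_v(C_v)]\le\mathbb E\sum_c\mu(c)F_v(c)\le\Lambda.$$
Jensen's inequality gives $H(C_v\mid X^{\rm out})\ge B-\beta_v$. Conditioning only on $x_1,\dots,x_{v-n}$ cannot decrease this entropy, and the entropy is always at most $B$.

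*Part 2.* Apply Gibbs' inequality with the distribution proportional to $F_v(\cdot)$. Together with Jensen's inequality and (3), this gives
$$H(C_v\mid\Pi)\le\mathbb E\log\frac{\sum_cF_v(c)}{F_v(C_v)}\le\beta_v.$$

*Part 3.* Fix $\ell\in[n]$, choose $v$ uniformly from $I$, and put $j=v-\ell+1$. Then $v-u_j=\ell^*$. By (1), the event $x_j\in G(u_j,v)$ has probability $q\ge1-3\alpha$. Conditioned on this event, the mean of $|G(u_j,v)|/U$ is at most $g(\ell^*)/q$. By Jensen's inequality,
$$\mathbb E\log f_j^{C_v}(x_j)\ge q\log\frac q{g(\ell^*)}+(1-q)\log\eta\ge(1-3\alpha)\log\frac1{g(\ell^*)}-O(\alpha b).$$
The last step uses $g\le1$ and $\log(1/\eta)\le b/2$. Sum over $\ell$ and apply Lemma 7. The terms $\alpha\Phi$, $n\alpha b$ and $\log\Lambda$ are all $O(n\eta)$. ∎

**Proof of Theorem 3.** Take $M=1$. Parts 1 and 3 give $0\le B-\Phi+O(n\eta)$. ∎

From now on, assume $B\le\Phi+R$ with $R\ge0$, and put $\hat R=R+n\eta\ge1$. A bar denotes the average over $\tau\in J$.

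**Lemma 9.** Let $1\le M\le n$. For each $\tau\in J$, let $P_\tau$ be a random variable that determines the key at every position outside $(\tau-n-M,\tau-n]$, and the *unordered set* of keys at positions inside it. Then
$$\overline{B-H(C_\tau\mid x_1,\dots,x_{\tau-n})}=O(\hat R), \tag{4}$$
$$\overline{H(C_{\tau-n},C_\tau\mid P_\tau)}=O(\hat R+M). \tag{5}$$

*Proof.* Both $\tau$ and $\tau-n$ lie in $I$, and $|J|\ge|I|/2$. The $\beta_v$ are nonnegative, so $\overline{\beta_\tau}$ and $\overline{\beta_{\tau-n}}$ are $O(\hat R+M)$. Taking $M=1$ and using Lemma 8(1) gives (4).

For (5), call the positions in $(\tau-n-M,\tau-n]$ *hidden*.

First let $v=\tau-n$. Every $u_j$ is at most $v-M$, so no function $f_j^c$ depends on a hidden key. The hidden positions all use the same function, so the product of their factors does not depend on their order. Hence $P_\tau$ determines $F_{\tau-n}(\cdot)$.

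Next let $v=\tau$, so that $\tau-n\le u_j\le\tau-M$. We can compute $C_{u_j}$ from $C_{\tau-n}$ by running the steps in $(\tau-n,u_j]$. These steps query and delete positions at most $\tau-n-M$, and insert positions greater than $\tau-n$. They use no hidden key. The steps after $\tau$ use no hidden key either, and the arguments $x_j$ with $j>\tau-n$ are not hidden. Hence $(P_\tau,C_{\tau-n})$ determines $F_\tau(\cdot)$.

By Lemma 8(2) and the chain rule, $H(C_{\tau-n},C_\tau\mid P_\tau)\le\beta_{\tau-n}+\beta_\tau$. ∎

## 4. The cost of one scale

Suppose a probe is the last probe to its cell in step $s$, and that the cell is next probed in step $s+\gamma$. We say that this probe has *gap* $\gamma\ge1$. Other probes have no gap. Define
$$\mathrm{cost}(m,M)=\frac1{|J|}\,\mathbb E\sum_{\text{probes with gap }\gamma<M}\min\{1,\gamma/m\}.$$
This is a sliding-window form of information-transfer accounting [8, 10].

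**Lemma 10.** If $2m_j\le M_j\le m_{j+1}$ for all $j$, then $\sum_j\mathrm{cost}(m_j,M_j)\le18t$.

*Proof.* Consider a probe with gap $\gamma$, and let $j_0$ be the first index with $M_{j_0}>\gamma$. The probe contributes nothing before $j_0$ and at most $1$ at $j_0$. For $j>j_0$ it contributes at most $\gamma/m_j\le2^{-(j-j_0-1)}$. Its total contribution is at most $3$, and the expected number of probes is at most $6t|J|$. ∎

**Proposition 11.** There is an absolute constant $K$ with the following property. Let $\lambda,m$ be positive integers with $M=\lambda m\le n$, and suppose that

- **(H1)** $\lambda\ge(KL)^8$,
- **(H2)** $Kt\log\lambda\le b$,
- **(H3)** $K\hat R\le\min\{M\log\lambda,\ mw\}$.

Then:

- **(a)** $\mathrm{cost}(m,M)\ge1/(KL)$.
- **(b)** If also $\lambda\ge Kt$, then $\mathrm{cost}(m,M)\ge1/480$.

The rest of this section proves the proposition. Put
$$k=\lceil K_1L\rceil,\qquad\kappa=\lceil120t\rceil.$$
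Here $K_1$ is a large absolute constant, and $K$ is chosen much larger than $K_1$. The constants hidden by $O(\cdot)$ in this section depend on neither. We may assume $20k\le KL\le\lambda^{1/8}$.

Set $\delta=1/k$ for part (a) and $\delta=1/24$ for part (b). Assume for contradiction that
$$\mathrm{cost}(m,M)<\delta/20. \tag{6}$$

### 4.1 Capped executions

Fix $\tau\in J$. Divide the *window* of steps $(\tau-M,\tau]$ into $\lambda$ *segments* of $m$ steps each. Let $d_{i,p}$ be the key deleted in the $p$th step of segment $i$. These are the keys at positions $(\tau-n-M,\tau-n]$. They form a $\lambda\times m$ matrix with rows $D_1,\dots,D_\lambda$.

Let $P_\tau$ consist of the keys at all other positions, together with the unordered set of entries of each column. Given $P_\tau$, the columns are ordered independently and uniformly. So
$$H(D_1,\dots,D_\lambda\mid P_\tau)=m\log\lambda!\ge M(\log\lambda-\log e). \tag{7}$$

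Fix a segment $i$. Let $C^-$ be the memory just before it, and let $\Delta$ be the set of cells on which $C^-$ and $C_\tau$ differ.

A *candidate* is a tuple $Q=(q_1,\dots,q_m)$ with $q_p\in\{d_{i,p},\dots,d_{\lambda,p}\}$. The *run of $Q$* executes segment $i$ from $C^-$, querying and deleting $q_p$ in place of $d_{i,p}$. The inserted keys are unchanged. Let $S(Q)$ be the set of cells this run probes, and let $C^Q$ be its final memory. Put
$$\mathrm{Bad}(Q)=\{z\in S(Q)\cap\Delta:\ C^Q(z)\ne C_\tau(z)\}.$$
A query in the run is *useful* if it returns yes and the yes-set just before it has size at most $\sqrt\alpha\,U$.

A candidate $Q$ is *qualified* if it obeys all of the following caps:

1. $|S(Q)|\le\kappa m$.
2. $|\Delta|\le\kappa M$.
3. At least $3m/4$ of its queries are useful.
4. $|\mathrm{Bad}(Q)|\le\delta m$.

Let $\mathcal Q_i$ be the family of qualified candidates. Define
$$V_i=(P_\tau,\ C_{\tau-n},\ C_\tau,\ D_1,\dots,D_{i-1}).$$
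From $V_i$ we can compute $C^-$ by running forward from $C_{\tau-n}$. Hence $V_i$ determines both the set of candidates and $\mathcal Q_i$.

**Lemma 12.** For every $i$, $\ \overline{\Pr[D_i\notin\mathcal Q_i]}\le1/5$.

*Proof.* We show that each cap fails with average probability at most $1/20$, using Markov's inequality.

As $\tau$ varies, a given step belongs to segment $i$ at most $m$ times, and to the window at most $M$ times. So $\overline{\mathbb E|S(D_i)|}\le6tm$ and $\overline{\mathbb E|\Delta|}\le6tM$. This handles caps 1 and 2.

By (F1), a true query fails to be useful with probability at most $\sqrt\alpha+\alpha/n$. Cap 3 therefore fails with probability at most $8\sqrt\alpha\le1/20$.

For cap 4, charge each cell of $\mathrm{Bad}(D_i)$ to its last probe in the segment, say in step $s$. The cell changes later in the window, so this probe has a gap $\gamma<M$. The segment must end at a step in $[s,s+\min\{\gamma,m\})$. A given probe is thus charged for at most $\min\{\gamma,m\}$ values of $\tau$. By (6),
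$$\overline{\mathbb E|\mathrm{Bad}(D_i)|}\le m\cdot\mathrm{cost}(m,M)<\delta m/20.\qquad\blacksquare$$

### 4.2 Large families are rich

Call $\mathcal Q_i$ *rich* if it contains $Q^1,\dots,Q^k$ such that

- each $Q^j$ has at least $m/2$ entries that occur in none of $Q^1,\dots,Q^{j-1}$, and
- $\big|\bigcup_j\mathrm{Bad}(Q^j)\big|\le m$.

**Lemma 13.** If $\mathcal Q_i$ is not rich, then $|\mathcal Q_i|\le\lambda^{3m/4}$.

*Proof.* Consider a subfamily in which every $k$ members satisfy the second condition. Greedily select members that have at least $m/2$ new entries. Since $\mathcal Q_i$ is not rich, the process stops with fewer than $k$ members. At that point, every member of the subfamily has fewer than $m/2$ new entries.

To specify a member, choose which coordinates are new. There are then at most $\lambda$ options for each new coordinate and at most $k$ for each other coordinate. So the subfamily has size at most
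$$2^m\lambda^{m/2}k^m\le\lambda^{5m/8}.$$

In part (a) we have $k\delta m=m$, so this bound applies to all of $\mathcal Q_i$.

In part (b), partition $\mathcal Q_i$ according to the set $\mathrm{Bad}(Q)$. The bound applies to each class. By caps 2 and 4, the number of classes is at most
$$\sum_{s\le m/24}\binom{\kappa\lambda m}{s}\le(24e\kappa\lambda)^{m/24}\le\lambda^{m/8},$$
where the last step uses $\lambda\ge Kt$. ∎

### 4.3 Rich families are rare

A rich family lets us describe $C_\tau$ by a message that is only slightly longer than $B$ bits, but carries much information about deleted keys. By (4), this cannot happen often. The hybrid memory and the separator below adapt those of [5, 8].

**Lemma 14.** For every $i$, $\ \overline{\Pr[\mathcal Q_i\text{ is rich}]}\le1/4$.

*Proof.* Fix $\tau$. Let $X=(x_1,\dots,x_{\tau-n})$, which includes the whole matrix $(d_{i',p})$. Let $\pi_\tau=\Pr[\mathcal Q_i\text{ is rich}]$.

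**Separators.** Let $N$ be the number of cells. By (H3), $N\le B\le\Phi+R=O(nw)$, so $\log N=O(w)$.

There is a fixed family $\mathcal Z$ of at most $2N\lambda^{2k\kappa m}$ sets of cells with the following property. Whenever $S,S'$ are disjoint, $|S|\le k\kappa m$ and $|S'|\le\kappa M$, some $Z\in\mathcal Z$ contains $S$ and is disjoint from $S'$.

To see this, include each cell in $Z$ independently with probability $1/\lambda$. A given pair is separated with probability at least
$$\lambda^{-k\kappa m}(1-1/\lambda)^{\kappa\lambda m}\ge\lambda^{-2k\kappa m}.$$
So $2N\lambda^{2k\kappa m}$ independent samples all fail with probability at most $e^{-2N}$. A union bound over the at most $3^N$ pairs proves the claim.

**The message.** We define a message $W$. Its first bit says whether $\mathcal Q_i$ is rich. If it is not rich, the rest of $W$ is $C_\tau$.

If it is rich, choose witnesses $Q^1,\dots,Q^k$ and let $S=\bigcup_jS(Q^j)$. By caps 1 and 2, we can choose $Z\in\mathcal Z$ that contains $S$ and is disjoint from $\Delta\setminus S$. Let $C^*$ be the memory string that equals $C^-$ on $Z$ and equals $C_\tau$ elsewhere.

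*Mark* a pair $(j,p)$ if the $p$th query in the run of $Q^j$ is useful and its key occurs in no earlier witness. By richness and cap 3, at least $km/4$ pairs are marked.

The message contains:

1. The string $C^*$.
2. The index of $Z$ in $\mathcal Z$.
3. The $m$ keys inserted in segment $i$, in order.
4. For each pair $(j,p)$, whether it is marked, and the row number $i'$ for which the $p$th entry of $Q^j$ is $d_{i',p}$.
5. One label for each $z\in S$, in address order. The label is "unchanged" if $z\notin\Delta$. Otherwise it is an index $j$ with $z\in S(Q^j)\setminus\mathrm{Bad}(Q^j)$, if one exists. Otherwise it is "explicit".
6. The values $C_\tau(z)$ of the explicit cells, in address order.

Every explicit cell lies in $\bigcup_j\mathrm{Bad}(Q^j)$, so there are at most $m$ of them. Pad item 5 to $k\kappa m$ labels and item 6 to $m$ words. Since $k+2\le\lambda$, items 2–6 take
$$O(mw+ktm\log\lambda)=O(1/K_1+1/K)\cdot kmb\le kmb/20$$
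bits. Here we used $w=Lb\le kb/K_1$ and (H2). Therefore
$$H(W)\le1+B+\pi_\tau\,kmb/20. \tag{8}$$

**$W$ and $X$ determine $C_\tau$.** Only the rich case needs an argument. From $X$ and items 3 and 4 we know the operations of each run. Simulate each run separately, starting from $C^*$.

The strings $C^*$ and $C^-$ agree on $Z\supseteq S(Q^j)$. So the $j$th simulation makes the same probes as the run of $Q^j$, and their memories agree on $Z$ throughout. We thus recover $S$, and each $C^{Q^j}$ on $S(Q^j)$. Items 1, 5 and 6 then give $C_\tau$ on $S$.

On $Z\setminus S$, which is disjoint from $\Delta$, we have $C_\tau=C^-=C^*$. Outside $Z$ we have $C_\tau=C^*$. Hence
$$H(C_\tau\mid X)\le H(W\mid X)=H(W)-I(W;X). \tag{9}$$

**$W$ carries information about $X$.** Fix the tape and a value $\omega$ that $W$ can take in the rich case. The simulations above are defined for $\omega$ together with *any* value of $X$.

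At a query in a simulation, define the *local yes-set* to be the set of keys $y$ for which Query$(y)$, issued at that point, would probe only cells of $Z$ and return yes. Say that $X$ *fits* $\omega$ if, at every marked query, the local yes-set contains the queried key and has size at most $\sqrt\alpha\,U$.

The true $X$ fits the true $W$. Indeed, the simulation agrees with the run on $Z$, so the local yes-set is contained in the yes-set of the run. Moreover, a marked query is useful and probes only cells of $Z$.

Now keep $\omega$ fixed and draw $X$ from its unconditioned distribution. Perform the simulations in order, exposing each matrix entry when it is first used. A marked query uses an entry that has not yet been exposed, while its local yes-set is already determined. By (F2), the condition at that query holds with conditional probability at most $2\sqrt\alpha$. Since $b\ge10$,
$$\Pr[X\text{ fits }\omega]\le(2\sqrt\alpha)^{km/4}\le2^{-kmb/10}.$$

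The distribution of $X$ given $W=\omega$ is supported on values that fit $\omega$. Its relative entropy from the unconditioned distribution is therefore at least $kmb/10$. Averaging over $W$ and the tape gives
$$I(W;X)\ge\pi_\tau\,kmb/10. \tag{10}$$

**Conclusion.** Combining (8), (9) and (10),
$$\pi_\tau\,kmb/20\le1+B-H(C_\tau\mid X).$$
By (4), the right side has average $O(\hat R)$. By (H3), $kmb\ge mw\ge K\hat R$. So $\overline{\pi_\tau}=O(1/K)\le1/4$. ∎

### 4.4 Proof of Proposition 11

Let $E_i$ be the event that $D_i\in\mathcal Q_i$ and $\mathcal Q_i$ is not rich. By Lemmas 12 and 14, $\overline{\Pr[E_i]}\ge1/2$.

Given $V_i$, the row $D_i$ has at most $\lambda^m$ possible values. Given also that $E_i$ holds, it has at most $\lambda^{3m/4}$, by Lemma 13. Hence
$$H(D_i\mid V_i)\le1+\big(1-\Pr[E_i]/4\big)\,m\log\lambda .$$
By (7) and the chain rule,
$$\sum_{i=1}^\lambda H(D_i\mid V_i)\ge M(\log\lambda-\log e)-H(C_{\tau-n},C_\tau\mid P_\tau).$$
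Combine these two bounds, average over $\tau$, and apply (5). The result is
$$\tfrac18M\log\lambda=O(\hat R+M).$$
For large $K$, this contradicts (H1) and (H3). So (6) is false, which proves both parts. ∎

## 5. Summing over scales

In this section, hidden constants may depend on the absolute constant $K$.

**Proof of Theorem 1.** Take $R=rn$. Then $B\le\Phi+R$ and $\hat R\le2rn$. Let $n'$ be the largest power of two that is at most $n$. Let $y_0$ be the smallest power of two that is at least $(8KrLt)^8$, and put $y_{j+1}=2^{y_j^2}$.

For every $j\ge0$ with $y_{j+1}\le\sqrt{\log n}$, define the integers
$$M_j=n'/y_j,\qquad m_j=n'/y_{j+1},\qquad\lambda_j=y_{j+1}/y_j.$$
Let $s$ be the number of such $j$. Each of these scales satisfies the hypotheses of Proposition 11(b):

- We have $\lambda_j\ge y_0$. This gives (H1) and $\lambda_j\ge Kt$.
- We have $KtL\log\lambda_j\le y_0y_{j+1}\le\log n\le w=Lb$. This gives (H2).
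- Since $\log\lambda_j\ge y_j^2/2$, we have $M_j\log\lambda_j\ge ny_j/4\ge2Krn$. Since $w\ge y_{j+1}^2$, we have $m_jw\ge ny_{j+1}/2\ge2Krn$. These give (H3).

Lemma 10, applied to the scales in increasing order of size, gives $s/480\le18t$.

On the other hand, $y_{s+1}>\sqrt{\log n}$ and $\log^*y_{j+1}\le\log^*y_j+2$. Therefore
$$\log^*n\le\log^*y_0+2s+O(1)\le\log^*(r+L)+\log^*t+2s+O(1).$$
Since $t\ge1$, it follows that $\log^*n-\log^*(r+L)=O(t)$. ∎

**Proof of Theorem 2.** Here $h=\log(n/\hat R)$. Since $\hat R\ge n\sqrt\alpha$, we have $h\le b/2$. Consider either of the two choices
$$(\lambda,\theta)=\big(\lceil(KL)^8\rceil,\ 1/(KL)\big)\qquad\text{or}\qquad(\lambda,\theta)=\big(\lceil(KLt)^8\rceil,\ 1/480\big).$$
We claim that $t\log\lambda=\Omega(\theta h)$ in both cases.

If (H2) fails, the claim is immediate from $h\le b/2$. Otherwise, use all the scales
$$m_j=\lceil K\hat R\rceil\lambda^j,\qquad M_j=\lambda m_j\le n\qquad(j\ge0).$$
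They satisfy (H1)–(H3), so each has cost at least $\theta$ by Proposition 11. Lemma 10 gives
$$18t\ge\theta\left(\frac{h-\log(2K)}{\log\lambda}-1\right).$$
Since $t\ge1$, the claim follows.

The first choice yields $t=\Omega(h/(L\log(2L)))$. The second yields $t\log(2Lt)=\Omega(h)$. So either $t\ge h$ or $t=\Omega(h/\log(2Lh))$, and the latter bound holds in both cases. ∎

## 6. Proofs of the corollaries

The filters of [1] meet their time and space bounds with high probability. To place them in our model, abort an operation that would exceed these bounds. On polynomial-length sequences, the resulting failure probability can be absorbed in the allowed errors after halving $\varepsilon$, at a cost of $O(n)$ bits.

**Corollary 4.** Existence follows from (A), after rounding $\varepsilon$ down to a power of two and increasing $k$ by one.

For the converse, $U\ge n/\varepsilon$ gives $\log(1/\varepsilon)-1\le b\le\log(1/\varepsilon)$. So Theorem 1 applies with $r=O(1)$. If $t=O(1)$, then $\log^*(r+L)\ge\log^*n-O(1)$. Hence $L=\Omega(\log^{(k)}n)$ for some constant $k$, and $b=w/L=O(\log n/\log^{(k)}n)$. ∎

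**Corollary 6.** With $\varepsilon=0$ we have $b=\log(U/n)$ and $\log\binom Un\le\Phi\le nb+2n$. The converse argument just given applies unchanged. ∎

**Corollary 5.** Here $L=O(1)$ and $\eta=n^{-\Omega(1)}$. Also $\varepsilon\le\alpha\le(1+1/n)\varepsilon$, so $\Phi=\log\frac{(n/\varepsilon)^n}{n!}-O(1)$.

For part 1, apply Theorem 1 with $r=O(\log^{(k)}n)$, for which $\log^*(r+L)\le\log^*n-k+O(1)$. The matching upper bound is (B).

For part 2, Theorem 1 gives $t=\Omega(\log^*n)$. In Theorem 2,
$$h\ge\min\{\log(n/R),\ \Omega(\log n)\}-O(1),$$
so also $t=\Omega(\log(n/R))$.

For tightness, we use Theorem 1.1 of [9]. It states that, for $R\ge n/\mathrm{polylog}\,n$, there is an exact dictionary with redundancy $R$ and expected time $O(\log^*n+\log(n/R))$ per operation.

Apply the fingerprint construction of [3]. Use the tape to hash keys into $[V]$, where $V=\lceil(n+1)/\varepsilon\rceil$. Store the distinct fingerprints in the dictionary of [9], with redundancy $R/2$. This takes at most $\log\frac{(n/\varepsilon)^n}{n!}+R/2+O(1)$ bits.

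Store the multiplicities greater than one in an ordinary hash table. By a Chernoff bound, there are $O(\varepsilon n+\log n)$ of them throughout the sequence, except with an inverse-polynomial probability as small as we like. They occupy $n^{1-\Omega(1)}=o(R)$ bits. A nonmember collides with a stored fingerprint with probability at most $n/V\le\varepsilon n/(n+1)$, which leaves room for the failure probability. ∎

## 7. What remains open

Our lower bounds count the probes of queries and updates together. They do not bound the update time when queries may be arbitrarily slow. We do not know whether Theorem 2 is tight for unbounded $L$, or for redundancy below $n/\mathrm{polylog}\,n$. Theorem 3 does not determine the optimal space for constant $\varepsilon$.
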